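\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ct}{ct}

\begin{document}

\title[Fluctuations of the level spacing distribution]{Gaussian fluctuations of the level spacing distribution for the circular and Gaussian $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 60F17, 60J67}
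\keywords{level spacings; $\beta$-ensembles; functional central limit theorem; Berry--Esseen bound; Loewner flow}

\begin{abstract}
The empirical distribution of level spacings in the circular unitary ensemble is known to have Gaussian fluctuations. The proof depends on determinantal correlations. Here the functional central limit theorem is obtained for every $\beta>0$. It holds, with one limit process, for the circular $\beta$-ensemble, for the $\Sine$ process, and for the unfolded spectrum of the Gaussian $\beta$-ensemble. The Kolmogorov distance between the empirical distribution of $n$ spacings and its limit therefore has exact order $n^{-1/2}$. For a general class of local statistics we also prove a Berry--Esseen bound $O(n^{-1/2+\ep})$. Both results follow by showing that the rest of the spectrum acts on a block of levels only through a small local dilation.
\end{abstract}

\maketitle

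\section{Introduction}

Random matrix theory is most often compared with data through the spacings between neighbouring levels \cite[Ch.~8]{Fo10}. One takes $n$ consecutive spacings $s_0,\dots,s_{n-1}$ from a single spectrum, scaled to have mean one, and forms
\begin{equation}\label{Fn}
F_n(s)=\frac1n\#\{0\le j<n:\ s_j\le s\}.
\end{equation}
This is compared with the limiting spacing distribution $F_\beta(s)$ for the Dyson index $\beta$. To judge the comparison one needs the size and the law of $F_n-F_\beta$. Donsker's theorem does not apply, because the spacings are coupled by a long range force.

For the classical compact groups, Katz and Sarnak \cite{KS99} bounded the mean of $\sup_s|F_n-F_2|$ by $O(n^{-1/6+\ep})$. Soshnikov \cite{So98} proved for these groups that the spacing counts, centred and divided by $\sqrt n$, converge to a Gaussian process. His method extends to the circular orthogonal ensemble, but it needs determinantal or Pfaffian formulas for all the correlation functions. For invariant ensembles on the line, convergence of $\sup_s|F_n-F_\beta|$ to zero is known for $\beta=1,2,4$ \cite{KS15}, and a polynomial rate is known for the unfolded spectrum when $\beta=2$ \cite{SV15}.

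For general $\beta$ there are central limit theorems for linear statistics \cite{Ki08,JM15,La21}. The spacing count is of a different kind: it involves correlations of all orders, and its variance is proportional to $n$. Dumaz and Malvy \cite{DM26} recently proved polynomial decay of the averaged truncated correlations of $\Sine$ for all $\beta$, and Boursier \cite{Bo22} found the sharp decay of gap correlations for the long range Riesz gas, with the logarithmic case excluded. We know of no central limit theorem for \eqref{Fn} at general $\beta$, nor of one for the full spectrum of a Gaussian ensemble.

Our description of a perturbation as a dilation follows a finding of Forrester, Li and Trinh \cite{FLT21}. For even $\beta$ they showed that the density of the circular Jacobi ensemble, near a fixed charge of strength $p$, satisfies
\begin{equation}\label{FLT}
\frac1N\rho_{N,\beta}\Big(\frac\theta N\Big)=\rho_{\infty,\beta}(\theta)+\frac pN\frac{d}{d\theta}\big[\theta\rho_{\infty,\beta}(\theta)\big]+O\Big(\frac1{N^2}\Big).
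\end{equation}
They found the same structure in the correlation kernels for $\beta=1,2,4$. The first correction is thus a dilation, and retuning the scale leaves an error of second order. We prove a pathwise statement of this type, in which the perturbation is the whole spectrum outside a block of levels. At $d$ levels from the ends of the block, the exterior acts as a dilation by $1+O(1/d)$, with a remainder $O(1/d^2)$, up to factors $n^\ep$. Since $\sum 1/d$ grows only logarithmically, adjacent blocks can be replaced by independent ones at almost no cost.

Fix $\beta>0$. Three spectra will be considered. In the circular $\beta$-ensemble the levels are $0=x_0<x_1<\dots<x_{N-1}<N$, extended by $x_{j+N}=x_j+N$, with probability density function (PDF) proportional to
\begin{equation}\label{CbE}
\prod_{0\le i<j\le N-1}\sin^\beta\frac{\pi(x_j-x_i)}N .
\end{equation}
Thus a uniformly chosen level has been rotated to the origin, and the spacings $s_j=x_{j+1}-x_j$ form a stationary sequence. The second spectrum is the limit $N\to\infty$, which is the $\Sine$ process of unit intensity seen from one of its points \cite{KSt09,VV09,Na14}. Averages over its spacings are written $\langle\cdot\rangle$, and $F_\beta(s)=\langle 1_{s_0\le s}\rangle$. The third is the Gaussian $\beta$-ensemble $\lambda_1<\dots<\lambda_N$, with PDF proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_je^{-\beta N\lambda_j^2/4}$. Its levels are the unfolded eigenvalues
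\[
x_j=N\int_{-\infty}^{\lambda_j}\varrho(\lambda)\,d\lambda,\qquad \varrho(\lambda)=\frac1{2\pi}\sqrt{(4-\lambda^2)_+}.
\]

A \emph{window} of length $n$ is a set of $n+1$ consecutive levels with deterministic labels, relabelled $x_0,\dots,x_n$. In the circular case any $n\le N$ is allowed. In the Gaussian case we require $N^\delta\le n\le N-1$ for some fixed $\delta>0$. In both cases the window may be the entire spectrum.

\begin{proposition}\label{Main1}
Let $\beta>0$, and take any sequence of windows with $n\to\infty$. Then $\sqrt n\,(F_n-F_\beta)$ converges in law in $D[0,\infty]$ to a centred Gaussian process $G_\beta$ with continuous paths and covariance
\begin{equation}\label{covG}
\E\,G_\beta(s)G_\beta(t)=\sum_{k\in\mathbb Z}\Big(\langle 1_{s_0\le s}1_{s_k\le t}\rangle-F_\beta(s)F_\beta(t)\Big).
\end{equation}
The series converges absolutely, and $\E\,G_\beta(s)^2>0$ for $0<s<\infty$. Furthermore
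\[
\sqrt n\,\sup_s|F_n(s)-F_\beta(s)|\longrightarrow\sup_s|G_\beta(s)|
\]
in law and in every moment.
\end{proposition}

In particular $\E\sup_s|F_n-F_\beta|\sim c_\beta n^{-1/2}$ with $0<c_\beta<\infty$, and the constant is the same for the three spectra.

A rate of convergence can be given for statistics of several neighbouring spacings. Write $\bs_j=(s_j,\dots,s_{j+m-1})$. For a Borel function $f:[0,\infty)^m\to[-1,1]$, its oscillation under small dilations is
\[
\omega_\eta f(\bt)=\sup\big\{|f(\bt')-f(\bt)|:\ |\log(t_i'/t_i)|<\eta\ \text{ for all } i\big\}.
\]
Let $\cF=\cF(m,L)$ consist of those $f$ with $\langle\omega_\eta f(\bs_0)\rangle\le L\eta$ for all $\eta>0$. For suitable $L$ this class contains all the indicators $1_{s_0\le s}$, all the indicators $1_{s_1\le rs_0}$ of the spacing ratio, and any given Lipschitz function bounded by one (see Proposition \ref{density}). Put
\[
S_n(f)=\sum_{j=0}^{n-m}\big(f(\bs_j)-\langle f\rangle\big),\qquad
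\sigma^2(f)=\sum_{k\in\mathbb Z}\big(\langle f(\bs_0)f(\bs_k)\rangle-\langle f\rangle^2\big).
\]

\begin{proposition}\label{Main2}
Let $\beta>0$ and $f\in\cF$. The series for $\sigma^2(f)$ converges absolutely. Suppose that $\sigma(f)>0$, and let $\mathsf N$ be the standard normal distribution function. Then for each $\ep>0$, uniformly over windows of length $n$,
\[
\sup_{x\in\mathbb R}\Big|\PP\big(S_n(f)\le x\,\sigma(f)\sqrt n\big)-\mathsf N(x)\Big|=O(n^{-1/2+\ep}).
\]
\end{proposition}

For a spacing count, $S_n(f)$ takes values in a lattice, so the exponent $1/2$ cannot be improved. We have not removed the factor $n^\ep$, and we do not evaluate \eqref{covG} in closed form.

The dilation estimate rests on an exact description of blocks of levels as images of independent Jacobi ensembles, which we derive from a Loewner flow. The martingale involved is the Coulomb gas martingale of $\mathrm{SLE}_\kappa(\rho)$ \cite{SW05}, integrated over the positions of the charges as in \cite{Du06}. Other connections between SLE and $\beta$-ensembles appear in \cite{Ca03,Li25}. Changes of variables between $\beta$-ensembles were used to prove universality in \cite{Sh14,BFG15}.

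Section \ref{S2} collects the finite $N$ results. The dilation estimate and the two propositions are proved in Section \ref{S3}. The Loewner flow calculation and two concentration estimates are in Appendix A.

\section{Preliminaries}\label{S2}

\subsection{Rigidity}
Constants $C,c>0$ may depend on $\beta,\delta,m,L$ and on exponents such as $\ep$ and $p$, but not on $n$ or $N$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable. An event holds \emph{with overwhelming probability} if it fails with probability at most $C_Dn^{-D}$ for every $D$.

\begin{proposition}\label{rigid}
Let $\ep>0$. With overwhelming probability, the levels in a window of length $n$ satisfy
\[
|x_j-x_i-(j-i)|\le n^\ep\qquad(0\le i,j\le n).
\]
In the Gaussian case, with overwhelming probability each unfolded level is also within $n^\ep$ of its rank in the full spectrum.
\end{proposition}

For the Gaussian ensemble this follows from \cite[Theorem 2.4]{BEY14}. That theorem states, for all $\beta,\xi>0$ and large $N$, that $\lambda_k$ is within $N^{-2/3+\xi}\min(k,N+1-k)^{-1/3}$ of the $k/N$ quantile of $\varrho$, except with probability $e^{-N^c}$. The other two cases are proved in Appendix \ref{A2}.

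\subsection{Pick functions}
Let $\Omega=\mathbb C\setminus((-\infty,0]\cup[1,\infty))$. Denote by $\cP$ the set of functions analytic on $\Omega$, real on $(0,1)$, and with nonnegative imaginary part in the upper half plane. By the Nevanlinna representation \cite[Ch.~II]{Do74}, each $\Phi\in\cP$ satisfies
\[
\Phi'(u)=\nu_\infty+\int_{\mathbb R\setminus(0,1)}\frac{\nu(dt)}{(t-u)^2}
\]
for a constant $\nu_\infty\ge0$ and a positive measure $\nu$. The coordinate
\[
\zeta=\log\frac u{1-u}
\]
maps $\Omega$ onto the strip $|\operatorname{Im}\zeta|<\pi$. The representation has three consequences.

\begin{enumerate}
\item[(P1)] The derivative $\partial_\zeta\Phi$ is a positive mixture of the functions $e^{\pm\zeta}$ and $\operatorname{sech}^2((\zeta-a)/2)$, $a\in\mathbb R$. Hence $|\partial_\zeta^r\Phi|\le C_r\,\partial_\zeta\Phi$ for real $\zeta$ and $r\ge1$. In particular, the values of $\partial_\zeta\Phi$ on an interval of bounded length are comparable.
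\item[(P2)] If $\Psi\in\cP$ maps $(0,1)$ into itself, then $\Psi(\Omega)\subset\Omega$, so $\Phi\circ\Psi\in\cP$ for all $\Phi\in\cP$. By the Schwarz--Pick lemma on the strip, $\Psi$ is $1$-Lipschitz on the real line in the coordinate $\zeta$.
\item[(P3)] The set $\{\Phi\in\cP:|\Phi(\frac12)|+\Phi'(\frac12)\le A\}$ is compact for locally uniform convergence. By (P1), so is the set of $\Phi\in\cP$ mapping $(0,1)$ into a fixed compact interval.
\end{enumerate}

\subsection{Blocks of levels and the Jacobi ensemble}
Let $J_n^{\alpha,\alpha'}$ be the law on $0<u_1<\dots<u_n<1$ with PDF proportional to
\[
\prod_{j=1}^nu_j^\alpha(1-u_j)^{\alpha'}\prod_{i<j}(u_j-u_i)^\beta .
\]
Set $q=(\beta-1)/2$ and $J_n=J_n^{q,q}$. A function $\Phi$ acts on a vector componentwise. The following is proved in Appendix \ref{A1}.

\begin{proposition}\label{cut}
\emph{(a)} Let $\alpha,\alpha'\ge q$ and $n_1,n_2\ge0$. A sample from $J^{\alpha,\alpha'}_{n_1+n_2+1}$ can be realised as
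\[
\big(\Psi_1(v^{(1)}),\ w,\ \Psi_2(v^{(2)})\big).
\]
Here $v^{(1)}\sim J_{n_1}^{\alpha,q}$, $v^{(2)}\sim J_{n_2}^{q,\alpha'}$ and the triple $(w,\Psi_1,\Psi_2)$ are independent, and $\Psi_1,\Psi_2\in\cP$ map $(0,1)$ into $[0,1]$.

\emph{(b)} The levels $(x_1,\dots,x_{N-1})$ of \eqref{CbE} can be realised as $\Phi(u)$, with $u\sim J_{N-1}$ and $\Phi\in\cP$ independent.
\end{proposition}

We call the operation in (a) a \emph{cut} at the label $n_1+1$. If $n_i\ge1$ then $\Psi_i$ almost surely maps $(0,1)$ into itself, so (P2) allows cuts to be repeated.

\begin{proposition}\label{blocks}
Take a window of length $n$, and integers $K\ge1$, $\ell\ge3$ with $K\ell\le n$. Let $y_j=x_j$, except in the Gaussian case, where $y_j$ is the corresponding eigenvalue before unfolding. The window can be realised so that
\begin{equation}\label{rep}
y_{(b-1)\ell+j}=\Phi_b(u^{(b)}_j)\qquad(1\le b\le K,\ 1\le j\le\ell-1),
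\end{equation}
where $\Phi_b\in\cP$ and $u^{(b)}\sim J_{\ell-1}$. The vectors $u^{(b)}$ are independent of each other and of the $\sigma$-field $\cE$ generated by $\Phi_1,\dots,\Phi_K$ and $y_\ell,y_{2\ell},\dots,y_{(K-1)\ell}$.
\end{proposition}

\begin{proof}
Call a random vector \emph{representable} if it has the law of $\Phi(u)$, with $\Phi\in\cP$ independent of $u\sim J_r$ for some $r$. By cutting, any run of consecutive components of a representable vector is representable. Further cuts at the multiples of $\ell$ give \eqref{rep} with the stated independence. So it suffices to show that $(y_1,\dots,y_{n-1})$ is representable. In the circular case this follows from Proposition \ref{cut}(b).

For $r\ge2$, representability is preserved under weak limits. Indeed, the event $\{u_1\in[\frac14,\frac13],\ u_2\in[\frac23,\frac34]\}$ has positive probability and is independent of $\Phi$. On this event (P1) gives
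\begin{equation}\label{tight}
|\Phi(\tfrac12)|\le|\Phi(u_1)|+|\Phi(u_2)|,\qquad \Phi'(\tfrac12)\le C\big(\Phi(u_2)-\Phi(u_1)\big).
\end{equation}
So the maps are tight by (P3), and any limit point represents the limit law. This settles the case of $\Sine$.

Finally, cutting $J_N^{\alpha,\alpha}$ at its first and last labels shows that its $N-2$ interior points are representable. As $\alpha\to\infty$, an increasing affine image of $J_N^{\alpha,\alpha}$ converges to the Gaussian ensemble. Hence $(\lambda_2,\dots,\lambda_{N-1})$ is representable.
\end{proof}

\begin{proposition}\label{density}
For $\Sine$, the vector $\bs_0$ has a density bounded by $Ce^{-c|\bs|}$.
\end{proposition}

\begin{proof}
The PDF \eqref{CbE} is log-concave. Log-concavity of measures is preserved by linear maps and by weak limits \cite{Bo74}, so the law of $\bs_0$ is log-concave. Since $\Sine$ has no multiple points, the map in \eqref{rep} is almost surely nonconstant, and it then has positive derivative. So the law of $\bs_0$ is absolutely continuous. Its density is log-concave \cite{Bo74}, and every log-concave density obeys a bound of the stated form.
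\end{proof}

It follows that $\log s_0$ and $\log(s_1/s_0)$ have bounded densities. This justifies the examples of functions in $\cF$ given in the Introduction, and shows that $F_\beta$ is continuous.

We also need to know that many points of the Jacobi ensemble lie within bounded $\zeta$-distance of a given one, even near the hard edges. For $1\le j\le\ell-1$ put
\[
d_j=\min(j,\ell-j).
\]

\begin{proposition}\label{jacobi}
Let $u\sim J_{\ell-1}$ have coordinates $\zeta_1<\dots<\zeta_{\ell-1}$, and write $d=d_j$, $d'=\lfloor d/2\rfloor$. There is an absolute constant $C_0$ such that, for every $D$,
\[
\PP(\zeta_{j+d'}-\zeta_{j-d'}>2C_0)\le C_Dd^{-D}.
\]
If $j=\ell/2$, the same bound holds for the probability that $\max|\zeta_{j\pm d'}|>C_0$.
\end{proposition}

\begin{proof}
The case $j=\ell/2$ is proved in Appendix \ref{A3}. In general, cut at those of the labels $j\pm d$ which differ from $0$ and $\ell$. This realises $(u_{j-d+1},\dots,u_{j+d-1})$ as $\Psi(v)$ with $v\sim J_{2d-1}$. Apply the central case to $v$, and then use (P2).
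\end{proof}

\section{The limit theorems}\label{S3}

\subsection{The local dilation}
The next result compares each block with its own copy of $\Sine$.

\begin{proposition}\label{dilation}
In the setting of Proposition \ref{blocks}, one can construct independent $\Sine$ spacing sequences $t^{(1)},\dots,t^{(K)}$, with each $(t^{(b)}_1,\dots,t^{(b)}_{\ell-2})$ independent of $\cE$, having the following property. Put $h^{(b)}_j=\log\big(s_{(b-1)\ell+j}/t^{(b)}_j\big)$. For each $\ep>0$, with overwhelming probability,
\begin{equation}\label{hbound}
|h^{(b)}_j|<\frac{n^\ep}{d_j},\qquad |h^{(b)}_{j+1}-h^{(b)}_j|<\frac{n^\ep}{d_j^2}
\end{equation}
for all $b$ and all $j$ with $d_j\ge n^\ep$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{blocks} to a $\Sine$ window of length $\ell$, with one block. Let $\tilde\Phi_1,\dots,\tilde\Phi_K$ be copies of the resulting map, independent of each other and of everything else. Using the \emph{same} Jacobi points as in \eqref{rep}, set
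\[
\tilde x^{(b)}_j=\tilde\Phi_b(u_j^{(b)}),\qquad t^{(b)}_j=\tilde x^{(b)}_{j+1}-\tilde x^{(b)}_j .
\]
These vectors are independent of each other and of $\cE$. Extend them independently to full $\Sine$ spacing sequences.

Let $\ep'=\ep/4$. We work on the event where Proposition \ref{rigid} holds with tolerance $n^{\ep'}$, for the window and for all the copies, and where $\zeta_{j+d'}-\zeta_{j-d'}\le2C_0$ in every block whenever $d_j\ge n^\ep$. By Proposition \ref{jacobi} and a union bound, this event has overwhelming probability. The remaining argument is deterministic, and we may assume that $n$ is large.

Fix a block and a label $j$ with $d=d_j\ge n^\ep$, and drop the index $b$. Parametrise $[\zeta_{j-d'},\zeta_{j+d'}]$ affinely by $[0,1]$. Let $\Theta$ and $\tilde\Theta$ denote $\Phi$ and $\tilde\Phi$ as functions on $[0,1]$, with $\Phi$ followed by the unfolding in the Gaussian case. By rigidity each increases by an amount comparable to $d$. We claim that
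\begin{equation}\label{Theta}
cd\le\Theta'\le Cd,\qquad|\Theta^{(r)}|\le C_rd\quad(r\ge1),
\end{equation}
and likewise for $\tilde\Theta$. When there is no unfolding this is (P1), because the $\zeta$-interval has length at most $2C_0$.

In the Gaussian case, let $\Lambda$ be the length of the eigenvalue interval covered by $\Phi$. Then (P1) gives \eqref{Theta} for $\Phi$, with $\Lambda$ in place of $d$. Let $\hat\jmath\ge d$ be the distance of the rank of our level from $\{0,N\}$, and put $\kappa=(\hat\jmath/N)^{2/3}$. By rigidity, every point of the eigenvalue interval is at distance $\asymp\kappa$ from $\{-2,2\}$. On the interval we therefore have $\varrho\asymp\kappa^{1/2}$ and $|\varrho^{(r)}|\le C_r\kappa^{1/2-r}$. Also $\Lambda\asymp d/(N\kappa^{1/2})\le C\kappa$. The chain rule now gives \eqref{Theta}.

Put $\Delta=\Theta-\tilde\Theta-(x_j-\tilde x_j)$. At the Jacobi points, rigidity gives $|\Delta|\le2n^{\ep'}$. Both maps are increasing and all spacings are at most $2n^{\ep'}$, so $\sup|\Delta|\le4n^{\ep'}$ on $[0,1]$. By \eqref{Theta}, $\sup|\Delta^{(r)}|\le C_rn$. The Landau--Kolmogorov inequality on $[0,1]$ reads
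\[
\sup|\Delta^{(i)}|\le C\Big(\sup|\Delta|+(\sup|\Delta|)^{1-i/r}(\sup|\Delta^{(r)}|)^{i/r}\Big).
\]
Taking $r>2/\ep'$ gives $|\Delta'|+|\Delta''|\le Cn^{2\ep'}$. Hence $H=\log(\Theta'/\tilde\Theta')$ satisfies
\[
|H|+|H'|\le Cn^{2\ep'}/d .
\]
By Cauchy's mean value theorem, $h_j$ is the value of $H$ at a point between the $j$-th and $(j+1)$-th Jacobi points. This gives the first bound in \eqref{hbound}. By \eqref{Theta}, the points corresponding to $h_j$ and $h_{j+1}$ are within $Cn^{\ep'}/d$ of each other, which gives the second.
\end{proof}

Thus near a label $j$ we have $\bs_j=e^{h}\bt_j$ up to relative errors $O(n^\ep/d_j^2)$. For smooth $f$ the first correction to $f(\bt_j)$ is $h\sum_it_i\partial_if$, the analogue of the derivative term in \eqref{FLT}. In what follows only the size of the dilation, given by the first bound in \eqref{hbound}, is needed.

\subsection{Sums over a window}
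Let $\ell=\lfloor n/K\rfloor\ge\max(3,m)$, and let $S_\ell^{(b)}(f)$ be the sum $S_\ell(f)$ formed from $t^{(b)}$. These $K$ variables are independent, identically distributed and centred.

\begin{proposition}\label{additive}
For $p\ge2$ and $\ep>0$, uniformly in $f\in\cF$ and $K$,
\begin{equation}\label{add}
\Big\|S_n(f)-\sum_{b=1}^KS^{(b)}_\ell(f)\Big\|_p\le CKn^\ep .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $n^\ep\ge m$. Put $\eta_j=2n^\ep/d_j$ and
\[
U_b=\sum_{j:\ d_j\ge2n^\ep}\omega_{2\eta_j}f(\bt_j^{(b)}).
\]
On the event \eqref{hbound}, for the labels in this sum, the components of $\bs_{(b-1)\ell+j}$ and $\bt^{(b)}_j$ have logarithms within $\eta_j$ of each other. The remaining labels number $O(Kn^\ep)$. So, with overwhelming probability,
\begin{align}
\Big|S_n(f)-\sum_bS_\ell^{(b)}(f)\Big|&\le CKn^\ep+\sum_bU_b,\label{U1}\\
\sum_{j=0}^{n-m}\omega_{1/n}f(\bs_j)&\le CKn^\ep+2\sum_bU_b.\label{U2}
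\end{align}
The left hand sides never exceed $4n$, so the exceptional event is negligible in $L^p$. We will use \eqref{U2}, for a $\Sine$ window, to bound the moments of $U_b$.

For a $\Sine$ spacing sequence $t$, define
\[
w_p(n)=1+\max_{n'\le n}\,\sup_{f\in\cF}\Big\|\sum_{j=0}^{n'-1}\omega_{1/n'}f(\bt_j)\Big\|_p,\qquad
\gamma_p=\limsup_{n\to\infty}\frac{\log w_p(n)}{\log n}\in[0,1].
\]
The labels with $2^i\le d_j<2^{i+1}$ are covered by $O(n^\ep)$ intervals of length $n'=\max(1,\lfloor2^i/(4n^\ep)\rfloor)$. For these labels, either $2\eta_j\le1/n'$ or $n'=1$. Summing over $i$, and using the definition of $\cF$ for the mean, we get
\begin{equation}\label{Ub}
\E U_b\le Cn^\ep\log n,\qquad\|U_b\|_p\le Cn^\ep(\log n)\,w_p(\ell).
\end{equation}
The $U_b$ are independent and nonnegative, so Rosenthal's inequality gives
\[
\Big\|\sum_bU_b\Big\|_p\le C\big(K\,\E U_1+K^{1/p}\|U_1\|_p\big).
\]
Take $K=\lfloor n^\theta\rfloor$ in \eqref{U2}, with $0<\theta<1$, and let $\ep\to0$. This yields
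\[
\gamma_p\le\max\big(\theta,\ \theta/p+(1-\theta)\gamma_p\big).
\]
If $\gamma_p>1/p$, this inequality fails for small $\theta$. Hence $\gamma_p\le1/p$. Since $\gamma_p$ is nondecreasing in $p$, it vanishes for all $p$. Now \eqref{U1} and \eqref{Ub} give \eqref{add}, after renaming $\ep$.
\end{proof}

With $K=1$, \eqref{add} says that a sum over any window differs from the $\Sine$ sum by $O(n^\ep)$ in every $L^p$.

\subsection{The variance and higher moments}

\begin{proposition}\label{decay}
For $\Sine$, uniformly in $f,g\in\cF$ and $k\ge1$,
\[
|\Cov(f(\bs_0),g(\bs_k))|\le Ck^{-2+\ep}.
\]
\end{proposition}

\begin{proof}
We may assume that $k$ is large. Use Proposition \ref{dilation} with $n=2k$, $K=2$ and $\ell=k$, and let $j=\lfloor k/2\rfloor$. Given $\cE$, the variables $f(\bs_j)$ and $g(\bs_{k+j})$ are independent. Their covariance is therefore that of their conditional means. Let $B$ be the event that \eqref{hbound} fails, and put $\eta=Ck^{-1+\ep}$. Since $\bt^{(1)}_j$ is independent of $\cE$,
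\[
\big|\E[f(\bs_j)\mid\cE]-\langle f\rangle\big|
\le\E\big[\,|f(\bs_j)-f(\bt_j^{(1)})|\ \big|\ \cE\big]\le L\eta+2\,\PP(B\mid\cE).
\]
The right hand side is $O(k^{-1+\ep})$ in $L^2$, and the same holds for $g$. Apply the Cauchy--Schwarz inequality.
\end{proof}

The exponent $2$ agrees with Dyson's prediction for the covariance of distant spacings; see \cite{RTK23} for the case $\beta=2$. Proposition \ref{decay} shows that \eqref{covG} and $\sigma^2(f)$ converge absolutely. It also gives, for $\Sine$,
\begin{equation}\label{var}
\Var S_n(f)=n\sigma^2(f)+O(n^\ep).
\end{equation}
Put $V(f)=\sum_{k\in\mathbb Z}|\Cov(f(\bs_0),f(\bs_k))|$, computed for $\Sine$.

\begin{proposition}\label{moments}
For $p\ge2$, uniformly over $f\in\cF$ and windows of length $n$,
\[
\|S_n(f)\|_p\le C\big(\sqrt{nV(f)}+n^{1/3+1/p}\big).
\]
\end{proposition}

\begin{proof}
Take $K=\lfloor n^{1/3}\rfloor$. We have $\Var S_\ell^{(1)}\le\ell V(f)$, so \eqref{add} and Rosenthal's inequality give
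\[
\|S_n\|_p\le C\big(\sqrt{nV(f)}+K^{1/p}\|S^{(1)}_\ell\|_p+Kn^\ep\big).
\]
Apply the same inequality to $S^{(1)}_\ell$, with the same $K$. The new blocks have length $O(n^{1/3})$, and their sums are bounded by twice their length. Since $K^{1/p}\sqrt\ell\le\sqrt n$, the result follows on taking $\ep<2/(3p)$.
\end{proof}

\begin{proposition}\label{positive}
For $0<s<\infty$, the function $f_s=1_{[0,s]}$ has $\sigma^2(f_s)>0$.
\end{proposition}

\begin{proof}
Fix a large even $\ell$. Take the full circular ensemble with $N=K\ell$, realised as in Proposition \ref{blocks}. All the levels $x_{b\ell}$ are then $\cE$-measurable. Let $Z_b$ count the spacings in block $b$ that do not exceed $s$. The $Z_b$ are conditionally independent, so
\[
\Var S_N(f_s)\ge\sum_b\E\Var(Z_b\mid\cE).
\]
By \eqref{add} with one block and \eqref{var}, it suffices to bound each term below by a positive constant independent of $N$ and $b$.

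By Propositions \ref{rigid} and \ref{jacobi} and (P1), we have $\Phi_b'(\frac12)\ge c\ell$ with probability at least $3/4$, where $c$ does not depend on $\ell$. By \eqref{tight} and $\E s_j=1$, we have $\Phi_b'(\frac12)\le A_\ell$ with probability at least $3/4$, for a constant $A_\ell$ independent of $N$. Suppose that both bounds hold. By (P1), $c'\ell\le\Phi_b'\le CA_\ell$ on $[\frac15,\frac34]$. We take $\ell$ so large that $c'\ell>10s$. Note also that $\Phi_b(\frac34)\le x_{b\ell}$ almost surely, because $u_{\ell-1}$ exceeds $\frac34$ with positive probability, independently of $\cE$.

Condition further on $u_1,\dots,u_{\ell-2}$, on the event $u_{\ell-2}\in[\frac15,\frac14]$, and consider the two alternatives
\[
u_{\ell-1}-u_{\ell-2}<\min\big(\tfrac14,\,s/(CA_\ell)\big),\qquad u_{\ell-1}\in[\tfrac25,\tfrac12].
\]
The penultimate spacing of the block is at most $s$ in the first case, and exceeds $s$ in the second. The last spacing exceeds $s$ in both cases, and the other spacings do not depend on $u_{\ell-1}$. So $Z_b$ takes different values in the two cases. By the explicit PDF of $J_{\ell-1}$, the conditioning event and the two alternatives have probabilities bounded below in terms of $\ell$, $s$ and $\beta$ only. This gives the required bound.
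\end{proof}

\subsection{The rate of convergence}
We now prove Proposition \ref{Main2}. Here constants may also depend on $f$. The argument uses the principle that a sum of independent, nearly Gaussian variables is closer to Gaussian than the classical Berry--Esseen bound indicates \cite{Zo97}. The form we need is derived below.

By \eqref{add} with $K=1$ and Markov's inequality, it is enough to treat $\Sine$. By \eqref{var} we may normalise by the exact variance. Let $W_n=S_n/\sqrt{\Var S_n}$. All its moments are bounded, by Proposition \ref{moments}. Let $\mathsf F_n$ be its distribution function, and put $D_n=\sup|\mathsf F_n-\mathsf N|$. Let $\gamma^*$ be the supremum of those $\gamma\le1/2$ for which $D_n=O(n^{-\gamma})$. Then $\gamma^*\ge0$, and we must show that $\gamma^*=1/2$.

Take $K=\lfloor n^\theta\rfloor$ with $0<\theta<1/2$, and put $\rho=\ell^{-\gamma^*+\ep}$. Splitting the integral at a small power of $\ell$, and using the moment bounds for the tails, gives
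\[
\int(1+x^2)\,|\mathsf F_\ell(x)-\mathsf N(x)|\,dx\le C\rho .
\]
The first two moments of $W_\ell$ are those of a standard normal. So integration by parts shows that its characteristic function $\varphi$ satisfies
\[
|\varphi(t)-e^{-t^2/2}|\le C\rho\min(|t|,|t|^3).
\]
For a small constant $c$ it follows that $|\varphi(t)|\le e^{-\min(t^2,1)/4}$ when $|t|\le c/\rho$. In this range,
\[
|\varphi(t)^K-e^{-Kt^2/2}|\le
\begin{cases}CK\rho|t|^3e^{-(K-1)t^2/4},&|t|\le1,\\ 2e^{-K/4},&|t|>1.\end{cases}
\]
Consider $K^{-1/2}$ times the sum of $K$ independent copies of $W_\ell$. By Esseen's smoothing inequality, its distribution function differs from $\mathsf N$ by at most
\[
C\int_{|t|\le c/\rho}|\varphi(t)^K-e^{-Kt^2/2}|\frac{dt}{|t|}+\frac{C\rho}{\sqrt K}\le\frac{C\rho}{\sqrt K}+Ce^{-K/4}\log n .
\]
By \eqref{add}, $S_n$ is within $Kn^\ep$ of $\sum_bS_\ell^{(b)}$ with overwhelming probability. By \eqref{var}, the ratio of their variances is $1+O(Kn^{\ep-1})$. Therefore
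\[
D_n\le C\rho K^{-1/2}+CKn^{\ep-1/2}.
\]
Letting $\ep\to0$ gives
\[
\gamma^*\ge\min\big(\theta/2+(1-\theta)\gamma^*,\ 1/2-\theta\big).
\]
If $\gamma^*<1/2$, this fails for small $\theta$. Hence $\gamma^*=1/2$, and Proposition \ref{Main2} is proved. \qed

\subsection{The functional limit}
It remains to prove Proposition \ref{Main1}. Write
\[
G_n(s)=\sqrt n\,(F_n(s)-F_\beta(s))=n^{-1/2}S_n(f_s).
\]
A finite linear combination $f$ of the functions $f_s$ is a multiple of an element of $\cF$. If $\sigma(f)>0$, Proposition \ref{Main2} applies. If $\sigma(f)=0$, then $n^{-1/2}S_n(f)\to0$ in $L^2$, by \eqref{add} and \eqref{var}. So the finite dimensional distributions of $G_n$ converge to centred Gaussian laws with covariance \eqref{covG}. The variances are positive by Proposition \ref{positive}.

For tightness, let $s<t$ and put $a=F_\beta(t)-F_\beta(s)$. The covariances of $f_t-f_s$ are bounded by $a$, and also by $C|k|^{-5/3}$ according to Proposition \ref{decay}. Hence $V(f_t-f_s)\le Ca^{2/5}$. For $p\ge42$, Proposition \ref{moments} gives
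\begin{equation}\label{incr}
\|G_n(t)-G_n(s)\|_p\le C(a^{1/5}+n^{-1/7}).
\end{equation}
The right hand side is at most $Ca^{1/5}$ when $a\ge\frac12n^{-2/3}$.

Let $M=\lceil n^{2/3}\rceil$, and choose $0=\tau_0<\dots<\tau_M=\infty$ with $F_\beta(\tau_i)=i/M$. Let $\hat G_n$ be the piecewise linear function on $[0,1]$ with $\hat G_n(i/M)=G_n(\tau_i)$. Then $\hat G_n(1)=0$, and by \eqref{incr},
\[
\|\hat G_n(a)-\hat G_n(a')\|_p\le C|a-a'|^{1/5}\qquad(0\le a,a'\le1).
\]
By Kolmogorov's criterion, the $\hat G_n$ are tight in $C[0,1]$, and $\sup|\hat G_n|$ is bounded in $L^p$. Since $F_n$ and $F_\beta$ are nondecreasing,
\[
\sup_s|G_n(s)-\hat G_n(F_\beta(s))|\le2\max_i|G_n(\tau_{i+1})-G_n(\tau_i)|+\sqrt n/M .
\]
The $L^p$ norm of the right hand side is at most $CM^{1/p-1/5}+n^{-1/6}$, which tends to zero. As $F_\beta$ is continuous on $[0,\infty]$, it follows that $G_n$ converges in law to a continuous process. The supremum converges in law, and it is bounded in every $L^p$, so its moments converge as well. This completes the proof of Proposition \ref{Main1}. \qed

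\appendix
\section*{Appendix A}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{subsection}{0}

\subsection{The Loewner flow}\label{A1}
We prove the two parts of Proposition \ref{cut} together.

For part (a), set $\sn z=z$, $\ct z=1/z$ and $\mu=0$. Take marked points $y_1<y_2<W<y_3<y_4$, where $y_1,\dots,y_4$ carry exponents $(q_1,q_2,q_3,q_4)=(\alpha,q,q,\alpha')$. Place $n_1$ ordered particles $z_i$ in $(y_1,y_2)$, and $n_2$ in $(y_3,y_4)$.

For part (b), rescale the circle to circumference $\pi$, and set $\sn z=\sin z$, $\ct z=\cot z$ and $\mu=1$. Take marked points $y_2<W<y_3$, with $q_2=q_3=q$. Place $N-1$ ordered particles in $(y_3,y_2+\pi)$.

In either case, define the weight
\[
\Pi(z;W,y)=\prod_{i<j}|\sn(z_j-z_i)|^\beta\prod_i\Big(|\sn(z_i-W)|\prod_k|\sn(z_i-y_k)|^{q_k}\Big).
\]
In part (a), first sample the point $w$ at the cut, and start from
\[
W=w,\qquad y_1=0,\qquad y_4=1,\qquad y_{2},y_3=w\mp\epsilon\min(w,1-w).
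\]
In part (b), start from $W=0$ and $y_2,y_3=\mp\epsilon$. Sample $z$ with PDF proportional to $\Pi$. Since $1+2q=\beta$, the law of $z$ converges as $\epsilon\to0$ to the required law, conditional on $w$ in part (a). This follows by dominated convergence after rescaling each interval to $(0,1)$, because $q>-1/2$.

\smallskip\noindent\emph{The dynamics.}
Move the $y_k$ and $z_i$ by the flow $\partial_tg_t=2\ct(g_t-W_t)$, with $g_0$ the identity. Write $\chi_k=\ct(y_k-W)$ and $\xi_i=\ct(z_i-W)$ for the evolved points. Let $Q_z$ be the law of the solution of
\begin{equation}\label{SDE}
dW=\sqrt{2\beta}\,dB-2\sum_kq_k\chi_k\,dt-2\beta\sum_i\xi_i\,dt,
\end{equation}
where $B$ is a Brownian motion. Let $Q_\emptyset$ be the law with the last sum omitted.

We first show that neither process explodes. Put $a_+=y_3-W$ and $a_-=W-y_2$. Explosion requires one of these to approach zero, since the other points are carried by a flow that is smooth away from $W$. The drift of $a_+$ is
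\[
(\beta+1)\ct a_++2\sum_{k\ne3}q_k\chi_k+2\beta\sum_i\xi_i .
\]
On the circle, suppose that $a_+\le\pi/2$, and regard a point as lying to the right of $W$ if it is at most $\pi/2$ ahead. Points to the left contribute at least $-C/a_-$. Particles to the right contribute positively. Apart from $y_3$ there is at most one marked point to the right, and it contributes at least $\min(0,\beta-1)\ct a_+$. The drift is therefore at least
\[
\frac{\beta+\min(1,\beta)}{a_+}-\frac C{a_-}.
\]
In this subsection constants may depend on the exponents and on the number of particles. It follows that there is a constant $\kappa_0\in(0,\frac12)$ such that the drift of $a_+$ is at least $\beta/a_+$ whenever $a_+\le\kappa_0(a_++a_-)$. The same holds for $a_-$.

The sum $a_++a_-$ is increasing. Fix a time $T\ge0$, and put $R=\kappa_0(a_++a_-)|_{t=T}$. After time $T$, while $a_\pm\le R$, it dominates a two dimensional Bessel process run at speed $2\beta$. Such a process never hits zero, and it reaches $R$ in finite time. Taking $T=0$ excludes explosion. Since $a_++a_-\ge2R$ after time $T$, we also see that
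\[
\tau=\inf\{t\ge T:\min(a_+,a_-)\ge R\}
\]
is almost surely finite, under both $Q_z$ and $Q_\emptyset$.

\smallskip\noindent\emph{The conditional law of the particles.}
Put
\[
M_t(z)=\Pi\big(g_t(z);W_t,y(t)\big)\prod_ig_t'(z_i).
\]
We use the identities $\ct'=-\ct^2-\mu$ and $\ct(a-b)(\ct a-\ct b)=-\ct a\,\ct b-\mu$. Under $Q_\emptyset$, It\^o's formula gives, for the evolved points,
\begin{align*}
d\log g_t'&=-2(\xi_i^2+\mu)\,dt\qquad\text{at the $i$-th particle},\\
d\log|\sn(z_j-z_i)|^\beta&=-2\beta(\xi_i\xi_j+\mu)\,dt,\\
d\log|\sn(z_i-y_k)|^{q_k}&=-2q_k(\xi_i\chi_k+\mu)\,dt,\\
d\log|\sn(z_i-W)|&=-\sqrt{2\beta}\,\xi_i\,dB+\Big(2\xi_i^2+2\xi_i\sum_kq_k\chi_k-\beta(\xi_i^2+\mu)\Big)dt .
\end{align*}
Adding these,
\[
d\log M_t=-\sqrt{2\beta}\sum_i\xi_i\,dB-\beta\Big(\sum_i\xi_i\Big)^2dt-\mu C_1\,dt
\]
for a constant $C_1$. Neither process explodes, so Girsanov's theorem shows that $Q_z$ has density $e^{\mu C_1\tau}M_\tau(z)/M_0(z)$ with respect to $Q_\emptyset$ on paths stopped at $\tau$.

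Now $z$ was sampled with PDF proportional to $M_0(z)$. Given the stopped path of $W$, it therefore has PDF proportional to $M_\tau(z)$. Equivalently, $g_\tau(z)$ has conditional PDF proportional to $\Pi(\,\cdot\,;W_\tau,y(\tau))$.

\smallskip\noindent\emph{The limit $T\to\infty$.}
On the line, the two intervals holding the particles shrink, so their lengths are at most one. Also $(a_++a_-)^2\ge16t$, so $R\ge4\kappa_0\sqrt T$. On the circle, $R\ge2\kappa_0\epsilon$, and the length $\Lambda=\pi-a_+-a_-$ of the interval satisfies $\dot\Lambda\le-2\sin\Lambda$. In both cases, the ratio of the interval lengths at time $\tau$ to $R$ is bounded by a deterministic quantity that tends to zero as $T\to\infty$.

Rescale each interval affinely to $(0,1)$. A factor of $\Pi$ that links a particle to $W$, or to the other interval or its endpoints, is then constant up to a uniform factor $1+o(1)$. On the circle, the remaining sines may be replaced by the corresponding distances with the same accuracy. So the conditional law of the rescaled particles is within total variation distance $o(1)$ of
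\[
J_{n_1}^{\alpha,q}\otimes J_{n_2}^{q,\alpha'}\quad\text{in part (a)},\qquad J_{N-1}\quad\text{in part (b)},
\]
uniformly in the path.

The original particles are recovered by undoing the affine rescaling and applying $g_\tau^{-1}$. This map depends only on the path. It is obtained from the time reversed flow, whose vector field $-2\ct(\,\cdot-W)$ increases imaginary parts in the upper half plane. So it maps the upper half plane into itself. It is also real and analytic across each of the intervals, which the flow keeps away from $W$. By reflection, the recovering maps belong to $\cP$. Their values on $(0,1)$ lie in $[0,1]$ in part (a), and in $[0,\pi]$ in part (b).

We have thus obtained the required representations up to an error $o(1)$ in total variation. By (P3), the maps and $w$ range over a compact set. Let $T\to\infty$ and then $\epsilon\to0$ along subsequences. Since $(\Psi,v)\mapsto\Psi(v)$ is continuous, Proposition \ref{cut} follows. \qed

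\subsection{Rigidity for the circular ensemble}\label{A2}
We use the following description from \cite{KN04} and \cite[\S2]{KSt09}. Let $\gamma_0,\gamma_1,\dots$ be independent and rotation invariant in the unit disk, with $\PP(|\gamma_k|^2>r)=(1-r)^{\beta(k+1)/2}$. Define $\psi_0(\theta)=\theta$ and
\[
\psi_{k+1}=\psi_k+\theta+2\operatorname{Im}\log\frac{1-\gamma_k}{1-\gamma_ke^{i\psi_k}}.
\]
Then $\psi_{N-1}$ is increasing in $\theta$ and vanishes at zero. The eigenangles of the rotation invariant circular $\beta$-ensemble are the solutions of $\psi_{N-1}(\theta)\in\upsilon+2\pi\mathbb Z$, where $\upsilon$ is an independent uniform angle.

Fix $0<\theta<\pi$. The sequence $m_k=\psi_k-(k+1)\theta$ is a martingale, with increments bounded by $2\pi|\gamma_k|$, and $\|\gamma_k\|_p\le C(k+1)^{-1/2}$. Put $k_0=\min(N-1,\lfloor1/\theta\rfloor)$. Burkholder's inequality gives
\[
\|m_{N-1}-m_{k_0}\|_p\le C\sqrt{\log(2+N\theta)} .
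\]
Apart from the addition of $\theta$, each step of the recursion is an increasing map that fixes $2\pi\mathbb Z$. So $\psi_k$ never crosses a multiple of $2\pi$ downwards, and $m_{k_0}-m_k\ge-2\pi-1$ for $k\le k_0$. This difference has conditional mean zero, so its absolute value has conditional mean at most $4\pi+2$. The increments are bounded, so the John--Nirenberg inequality for martingales gives $\|m_{k_0}\|_p\le C$.

Rescale to unit density and extend periodically. We have shown that the number $\#I$ of points in an interval $I$ satisfies
\begin{equation}\label{count}
\|\#I-|I|\|_p\le C\log(2+|I|),
\end{equation}
uniformly in $N$.

For the labelled ensemble \eqref{CbE}, $\PP(|x_j-j|>t)$ equals the mean number of points of the rotation invariant process in $[0,1)$ whose distance to their $j$-th successor differs from $j$ by more than $t$. If there is such a point, then the count in one of the intervals $(1,j+t]$ and $[0,j-t+1]$ differs from its length by at least $t$. The second interval is needed only when $t<j$. By the Cauchy--Schwarz inequality and \eqref{count},
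\[
\PP(|x_j-j|>t)\le C\big(t^{-1}\log(2+j+t)\big)^{p/2}\qquad(t\ge2)
\]
for every $p$. Taking $t=n^\ep/2$ and a union bound over $j\le n$ proves Proposition \ref{rigid} in the circular case.

The same description of the labelled law, with the uniform integrability given by \eqref{count}, shows that convergence of the point process to $\Sine$ implies convergence of the spacing sequence. The bound passes to this limit. \qed

\subsection{The central points of the Jacobi ensemble}\label{A3}
Let $u\sim J_r$ with $r=2d-1$, and substitute $u_j=\sin^2(\phi_j/2)$. The PDF of $0<\phi_1<\dots<\phi_r<\pi$ is proportional to $e^{-\mathcal H}$, where
\[
\mathcal H=-\beta\sum_j\log\sin\phi_j-\beta\sum_{i<j}\log\Big(\sin\frac{\phi_j-\phi_i}2\,\sin\frac{\phi_j+\phi_i}2\Big).
\]
Since $-(\log\sin)''\ge1$, the Hessian of $\mathcal H$ is at least $\beta(r+1)/2$ times the identity. By the theorem of Stieltjes, the minimiser $\phi^*$ is such that the $\cos\phi_j^*$ are the zeros of the Legendre polynomial of degree $r$. By the inequalities of Bruns, $\phi_j^*=\pi j/(2d)+O(1/d)$. For both facts see \cite[Theorems 6.7.1 and 6.21.2]{Sz75}.

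Put $v=\phi-\phi^*$, so that $v\cdot\nabla\mathcal H\ge\frac\beta2(r+1)|v|^2$. The PDF vanishes on the boundary, so for integers $p\ge1$ integration by parts gives
\[
\frac\beta2(r+1)\,\E|v|^{2p}\le\E\big[|v|^{2p-2}\,v\cdot\nabla\mathcal H\big]=(r+2p-2)\,\E|v|^{2p-2}.
\]
Hence all moments of $|v|$ are bounded uniformly in $d$.

Let $d$ be large. If $\phi_{d-d'}<\pi/8$, then $\phi_j<\pi/8$ for all $d/3\le j\le d/2$, whereas $\phi_j^*\ge\pi/6-O(1/d)$ for these $j$. This forces $|v|^2\ge cd$, an event of probability $O(d^{-D})$ for every $D$. By symmetry the same bound holds for the event $\phi_{d+d'}>7\pi/8$. This proves the central case of Proposition \ref{jacobi}, with $C_0=2\log\cot(\pi/16)$. \qed

\end{document}
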